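\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathbb W}
\newcommand{\Hei}{\mathbb H}
\newcommand{\uno}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\nab}{\overline\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\df}{\operatorname{def}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}
\title[Minimal boundaries in Carnot groups]{Minimal boundaries in Carnot groups:\\ the dimension of the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
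Let $E$ minimize the perimeter in a Carnot group of step $s$ and homogeneous dimension $Q$. We prove that $E$ has a unique tangent, a vertical halfspace, at all boundary points outside a set of Hausdorff dimension at most $Q-1-\frac1{s+1}$. The bound improves to $Q-3$ in step 2, and to $Q-4$ for sets with constant horizontal normal in any step. These two bounds are optimal. In the first Heisenberg group we also prove, without a priori regularity assumptions, that minimal boundaries are ruled by horizontal segments, and we show that their singular set can be dense.
\end{abstract}
\maketitle

\section{Introduction}

De Giorgi's theory of perimeters has two parts. The first describes an arbitrary set of finite perimeter at almost every point of its boundary. The second, completed by Federer's dimension estimate \cite{Fed70}, shows that for a minimizer the exceptional points form a set of lower dimension. This paper is about the second part, in a Carnot group $\G$ of step $s$ and homogeneous dimension $Q$.

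Let $X_1,\dots,X_m$ be an orthonormal basis of the horizontal layer. A set $E$ has locally finite perimeter in an open set $\Omega$ if $D\uno_E=(X_1\uno_E,\dots,X_m\uno_E)$ is a Radon measure there. We write $D\uno_E=\nu_E|D\uno_E|$ and $\partial E=\supp|D\uno_E|\subset\Omega$. Given $\Lambda\ge0$, such a set is a \emph{$\Lambda$-minimizer} if
$$|D\uno_E|(A)\le|D\uno_F|(A)+\Lambda|E\Delta F|\qquad\text{whenever $A$ is open and }E\Delta F\Subset A\Subset\Omega,$$
where $|\cdot|$ is the Haar measure. It is a \emph{minimizer} if $\Lambda=0$. Isoperimetric sets are $\Lambda$-minimizers. The boundary of a $\Lambda$-minimizer has dimension $Q-1$ for the Carnot--Carath\'eodory distance.

We call $x\in\partial E$ \emph{regular} if it belongs to the reduced boundary and the sets $\delta_{1/r}(x^{-1}E)$ converge locally in measure, as $r\downarrow0$, to the vertical halfspace with inner normal $\nu_E(x)$. The other points of $\partial E$ form the singular set $\Sing(E)$.

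Franchi, Serapioni and Serra Cassano \cite{FSC} proved that tangents at points of the reduced boundary have constant horizontal normal. They also proved that sets with constant normal are vertical halfspaces in step 2, but not in the Engel group. Ambrosio, Kleiner and Le Donne \cite{AKL} showed that in any step, at almost every point, one of the tangents is a halfspace. They raised the question of the regularity of sets with constant normal. These sets are calibrated, hence minimizers \cite{BSV}, so their question is a special case of the regularity problem for minimal boundaries. Bellettini and Le Donne analysed these sets in the Engel group \cite{BL1} and proved their rectifiability in step at most 4 \cite{BL2}; see also \cite{DLMV}. For minimizers one has density estimates \cite{LR,KKLS} and, in Heisenberg groups, a Lipschitz approximation \cite{Mon}. None of these results gives a dimension bound below $Q-1$ for the singular set of a general minimizer, even in the first Heisenberg group $\Hei^1$. Our main result is such a bound in every Carnot group.

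\begin{theorem}\label{main}
Let $E$ be a $\Lambda$-minimizer in an open subset of a Carnot group of step $s$. Then:
\begin{itemize}
\item[(i)] $\dim\Sing(E)\le Q-1-\frac1{s+1}$;
\item[(ii)] if $s=2$ and $\Lambda=0$, then $\dim\Sing(E)\le Q-3$;
\item[(iii)] if $\nu_E$ is constant, then $\dim\Sing(E)\le Q-4$.
\end{itemize}
\end{theorem}

The bound (ii) is attained in $\Hei^1$ and in all free groups of step 2, and (iii) is attained in the Engel group. We do not claim that (i) is optimal. In higher step our examples only show that $Q-3$ cannot be improved, and we leave open whether this bound always holds.

In $\Hei^1$ the singular set has dimension at most 1, inside a boundary of dimension 3, and we can describe the boundary further.

\begin{theorem}\label{ruled}
Let $E$ be a minimizer in an open subset of $\Hei^1$. Then $E$ has locally finite Euclidean perimeter, and $|D\uno_E|$-a.e. point $x$ is the midpoint of a horizontal segment contained in $\partial E$ and orthogonal to $\nu_E(x)$.
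\end{theorem}

The ruling has been obtained under assumptions such as $C^1$ or Euclidean Lipschitz regularity \cite{CHY,CCM,NS}, and it is the standing hypothesis in \cite{You}. The first conclusion of Theorem~\ref{ruled} is false in step 3, even for sets with constant normal \cite{BL2}.

The Euclidean proof of the dimension estimate starts from the fact that regular points form an open set. This fails here: in Section~\ref{sex} we construct a minimizer in $\Hei^1$ whose singular set is \emph{dense} in its boundary. We therefore count, at each scale, the balls in which $E$ is not flat. There are two reasons why a ball may have to be counted.

The first is that the normal may oscillate. Averaging over left translations lowers the total variation by an amount which measures this oscillation, and minimality bounds that amount (Section~\ref{sexc}). The passage from such a fractional estimate to a dimension bound is familiar for elliptic systems \cite{Min}. In step 2 we reach the optimal exponent through an elliptic approximation whose vertical derivatives obey a weighted $L^2$ bound with only a logarithmic loss (Section~\ref{stwo}). Coupling horizontal and vertical Caccioppoli inequalities is an idea from the theory of the $p$-Laplacian \cite{Zho}. Penalized elliptic approximations also appear in the recent proof of Pansu's conjecture \cite{CKL}.

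The second reason, specific to step at least 3, is that a constant normal does not force flatness. As in \cite{AKL}, we produce new invariant directions from the adjoint action and a blow-up. Our blow-ups take place in the free group and leave the normal direction unscaled; such stretchings are used in $\Hei^1$ in \cite{NY}. Along an invariant direction the perimeter density is a nonnegative polynomial, and the fact that its real zeros are at least double accounts for the codimension 3 in (iii) (Section~\ref{sconst}). A stopping time argument extends the count to sets with almost constant normal (Section~\ref{salmost}). Theorem~\ref{ruled} is proved in Section~\ref{sruled}.

\section{Main notions}

\subsection{Carnot groups and perimeter}
The Lie algebra $V_1\oplus\dots\oplus V_s$ of $\G$ consists of left invariant vector fields, and we assume $m=\dim V_1\ge2$. We denote by $e$ the identity, by $\delta_r$ the dilations, by $d$ the Carnot--Carath\'eodory distance and by $B_r(x)$ its open balls. We set $\nabla u=(X_1u,\dots,X_mu)$. The first $m$ exponential coordinates define a homomorphism $x\mapsto\hat x\in\R^m$, and $H_\xi=\{x:\langle\xi,\hat x\rangle>0\}$ is the vertical halfspace with inner normal $\xi$. Integrals with no measure indicated are taken with respect to the Haar measure, which is bi-invariant.

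We use the coarea formula, the relative isoperimetric inequality and the compactness theorem for sets of finite perimeter \cite{GN}. The reduced boundary $\mathscr FE$ is the set of $x\in\partial E$ at which the means of $\nu_E$ on $B_r(x)$ converge to a unit vector, still denoted by $\nu_E(x)$. A \emph{tangent} at $x$ is a limit point of $\delta_{1/r}(x^{-1}E)$ as $r\downarrow0$. We need two results of \cite{FSC}, restated in \cite[Section 5]{AKL}. If $x\in\mathscr FE$, the rescaled sets are relatively compact, and every tangent $F$ satisfies $e\in\partial F$ and $\nu_F\equiv\nu_E(x)$. If in addition $s=2$, then $F=H_{\nu_E(x)}$, so that $x$ is regular.

All our dimension bounds rest on the following elementary fact. If $N_k$ is covered by $C2^{ka}$ balls of radius $C2^{-k}$ for all large $k$, then
\begin{equation}\label{limsup}
\dim\bigl(\limsup_kN_k\bigr)\le a.
\end{equation}
A negative bound means that the set is empty.

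\subsection{Minimizers and excess}
From now on $E$ is a $\Lambda$-minimizer in $\Omega$, $\mu=|D\uno_E|$ and $\nu=\nu_E$. By the isoperimetric inequality $E$ is quasiminimal in small balls, so the density estimates of \cite{KKLS} hold (see also \cite{LR}). That is, for each compact $K\subset\Omega$, all $x\in K\cap\partial E$ and all $r<r_K$,
\begin{equation}\label{dens}
\begin{gathered}
|B_r(x)\cap E|\ge cr^Q,\qquad|B_r(x)\setminus E|\ge cr^Q,\\
cr^{Q-1}\le\mu(B_r(x))\le Cr^{Q-1}.
\end{gathered}
\end{equation}
Constants may depend on the group, on $E$, and on the compact sets and cutoff functions involved, but never on $r$.

Let $\psi\in C_c^\infty(\Omega;[0,1])$, and let $v$ be a $W^{1,1}$ function near $\supp\psi$ with values in $[0,1]$. Comparing $E$ with the superlevel sets of $\psi v+(1-\psi)\uno_E$ and using the coarea formula, we get
\begin{equation}\label{comp}
\int\psi\,d\mu\le\int\psi|\nabla v|+\int(|\nabla\psi|+\Lambda\psi)\,|v-\uno_E|.
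\end{equation}
The \emph{excess} is
$$\Exc(x,r)=r^{1-Q}\min_{\xi\in\R^m}\int_{B_r(x)}|\nu-\xi|^2\,d\mu.$$
Restricting $\xi$ to unit vectors changes it at most by a factor 4.

\begin{lemma}\label{leb}
Let $\gamma>0$. Suppose that $\int_K\Exc(x,r)\,d\mu(x)=O(r^\gamma)$ for every compact $K\subset\Omega$. Then $\dim(\partial E\setminus\mathscr FE)\le Q-1-\gamma$.
\end{lemma}
\begin{proof}
Fix $\eta>0$. For $r=2^{-k}$ let $N_k=\{x\in K\cap\partial E:\Exc(x,r)>r^\eta\}$. If $x\in N_k$, then $\Exc(\cdot,2r)\ge cr^\eta$ on $B_r(x)$. By \eqref{dens}, a $2r$-separated subset of $N_k$ has at most $Cr^{1-Q+\gamma-\eta}$ points. So $\limsup N_k$ has dimension at most $Q-1-\gamma+\eta$.

Let $x\in K\cap\partial E$ lie outside this set. For large $k$, the means of $\nu$ on $B_{2^{-k}}(x)$ and on $B_{2^{-k-1}}(x)$ differ by at most $C2^{-k\eta/2}$. Hence they converge to some $\xi$, and $\int_{B_r(x)}|\nu-\xi|^2d\mu=o(r^{Q-1})$. Thus $|\xi|=1$ and $x\in\mathscr FE$. Since $\eta$ and $K$ are arbitrary, the lemma follows.
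\end{proof}

\section{The excess decays in the mean}\label{sexc}

Fix a \emph{right} invariant Riemannian metric on $\G$, and let $O_r=O_r^{-1}$ be its ball of small radius $r$ about $e$. The ball about $p$ is $O_rp$. For $p$ in a compact set, the standard comparison of the two distances reads
\begin{equation}\label{balls}
B_{cr}(p)\subset O_{r/2}\,p\subset O_rp\subset B_{Cr^{1/s}}(p).
\end{equation}
For a function $v$ and a measure $\sigma$ put
$$v_r(p)=\frac1{|O_r|}\int_{O_r}v(gp)\,dg,\qquad\sigma_r(p)=\frac{\sigma(O_rp)}{|O_r|}.$$
This averaging is self-adjoint and commutes with left invariant vector fields. In particular $\nabla(\uno_E)_r=(\nu\mu)_r$. For $\psi\in C_c^\infty(\Omega;[0,1])$ we consider the loss of total variation
$$I_\psi(r)=\int\psi\,\bigl(\mu_r-|(\nu\mu)_r|\bigr).$$

\begin{lemma}\label{loss}
If $\psi=1$ near the compact set $K$, then $\int_K\Exc(x,cr)\,d\mu(x)\le CI_\psi(r)$ for small $r$.
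\end{lemma}
\begin{proof}
Choose a Borel field of unit vectors $\xi$ with $\langle\xi,(\nu\mu)_r\rangle=|(\nu\mu)_r|$. By Fubini's theorem,
$$I_\psi(r)=\frac12\int h\,d\mu,\qquad h(y)=\frac1{|O_r|}\int_{O_ry}\psi(p)\,|\nu(y)-\xi(p)|^2\,dp.$$
For $x\in K$ let $\xi_x$ be the mean of $\xi$ on $O_{r/2}\,x$. If $y\in B_{cr}(x)$, then $O_{r/2}\,x\subset O_ry$, so $|\nu(y)-\xi_x|^2\le Ch(y)$. Hence $\Exc(x,cr)\le Cr^{1-Q}\int_{B_{cr}(x)}h\,d\mu$. Integrate in $x$ and use the upper bound in \eqref{dens}.
\end{proof}

\begin{proposition}\label{rough}
In every Carnot group $I_\psi(r)\le Cr^{1/s}$. Consequently
$$\dim(\partial E\setminus\mathscr FE)\le Q-1-\frac1s.$$
\end{proposition}
\begin{proof}
By \eqref{dens}, the $t$-neighbourhood of $\partial E$ has locally measure $O(t)$. By \eqref{balls}, $(\uno_E)_r=\uno_E$ a.e. outside the $Cr^{1/s}$-neighbourhood. So $\|(\uno_E)_r-\uno_E\|_{L^1(K)}\le Cr^{1/s}$ for compact $K\subset\Omega$. Applying \eqref{comp} to $v=(\uno_E)_r$, we obtain
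$$\int\psi\mu_r=\int\psi_r\,d\mu\le\int\psi\,d\mu+Cr\le\int\psi|(\nu\mu)_r|+Cr^{1/s}.$$
The second assertion follows from Lemmas~\ref{loss} and~\ref{leb}.
\end{proof}

\section{The optimal decay in step 2}\label{stwo}

In this section $s=2$ and $\Lambda=0$. Fix a Euclidean ball $A\Subset\Omega$, in exponential coordinates, with $\mu(\partial A)=0$. Write $\ell=\log(1/r)$.

\begin{theorem}\label{sharp}
For $\psi\in C^\infty_c(A;[0,1])$ and small $r$ we have $I_\psi(r)\le Cr^2\ell^4$.
\end{theorem}

This implies Theorem~\ref{main}(ii). Indeed, by Lemma~\ref{loss}, Lemma~\ref{leb} applies with every $\gamma<2$, and in step 2 all points of $\mathscr FE$ are regular.

\subsection{An elliptic approximation}
Choose a basis $T_1,\dots,T_l$ of $V_2$ consisting of commutators $[X_i,X_j]$. These fields are central. Put $\mathbf Tu=(T_1u,\dots,T_lu)$ and $\nab u=(\nabla u,\mathbf Tu)$.

Let $f^\varrho(p)=\int\uno_E(gp)k_\varrho(g)\,dg$, where $k_\varrho$ is a standard smooth probability density supported in $O_\varrho$. On compact sets the derivatives of $f^\varrho$ of order $j$ are $O(\varrho^{-j})$. As in the proof of Proposition~\ref{rough},
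\begin{equation}\label{moll}
\|f^\varrho-\uno_E\|_{L^1(K)}\le C\varrho^{1/2},\qquad\int\chi|\nabla f^\varrho|\le\int\chi\,d\mu+C\varrho
\end{equation}
for compact $K\subset\Omega$ and $\chi\in C_c^\infty(\Omega;[0,1])$. We set
$$f=f^{r^{12}},\qquad b=f^{r^{60}},\qquad\lambda=r^{24},\qquad\eps=r^{150},$$
so that on $A$
\begin{equation}\label{fid}
\lambda\bigl(|\nab f|^2+|\nab\,\nab f|\bigr)\le C.
\end{equation}
Let $u$ be the minimizer in $b+W^{1,2}_0(A)$ of
$$\mathcal J(u)=\int_A\sqrt{\eps^2+|\nabla u|^2}+\frac\eps2|\nab u|^2+\frac\lambda2(u-f)^2.$$
By truncation $0\le u\le1$. The integrand is smooth and uniformly convex in the Euclidean gradient, with bounded Hessian, so $u$ is smooth in $A$ by the classical theory \cite{LU}. Put
$$\omega=\sqrt{\eps^2+|\nabla u|^2},\qquad z=\frac{\nabla u}\omega,\qquad a=z+\eps\nabla u.$$
The Euler--Lagrange equation is
\begin{equation}\label{EL}
\sum_iX_ia_i+\eps\sum_kT_k^2u=\lambda(u-f).
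\end{equation}
For any vector field $V$ we have $Vz=\omega^{-1}(I-z\otimes z)V\nabla u$. The eigenvalues of $I-z\otimes z$ lie in $[\eps^2/\omega^2,1]$, and therefore
\begin{equation}\label{ell}
\langle Vz,V\nabla u\rangle\ge\omega|Vz|^2,\qquad\langle Vz,V\nabla u\rangle\ge\eps^2\omega^{-3}|V\nabla u|^2.
\end{equation}

\begin{lemma}\label{approx}
For every $v\in b+W^{1,2}_0(A)$ with $0\le v\le1$ we have $\int_A\omega\le\int_A|\nabla v|+Cr^{30}$. Moreover
$$\eps\int_A|\nab u|^2\le Cr^{30},\qquad\|u-\uno_E\|_{L^1(A)}\le Cr^3,\qquad\limsup_{r\downarrow0}\int_A\omega\le\mu(A).$$
\end{lemma}
\begin{proof}
Extend $v$ by $b$, and take a cutoff $\chi$ equal to 1 near $\overline A$. By \eqref{moll} and \eqref{comp}, $\int\chi|\nabla b|\le\int\chi|\nabla v|+Cr^{30}$. Hence
$$\int_A|\nabla b|\le\int_A|\nabla v|+Cr^{30}.$$
On the other hand,
$$\mathcal J(u)\le\mathcal J(b)\le\int_A|\nabla b|+C\eps r^{-120}+C\lambda r^6\le\int_A|\nabla b|+Cr^{30}.$$
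These two inequalities give the first claim. Taking $v=u$ in them, we see that the two quadratic terms of $\mathcal J(u)$ are $O(r^{30})$. So $\|u-f\|_{L^2(A)}\le Cr^3$, and \eqref{moll} gives the $L^1$ bound. Finally $\limsup\int_A|\nabla b|\le\mu(\overline A)=\mu(A)$.
\end{proof}

\subsection{The vertical derivatives}

\begin{proposition}\label{vert}
For $\zeta\in C^\infty_c(A;[0,1])$ we have $\displaystyle\int\zeta^2\frac{|\mathbf Tu|^2}\omega\le C\ell^4$.
\end{proposition}
\begin{proof}
Let $\mathcal A=1+\int\zeta^2|\mathbf Tu|^2/\omega$. We use throughout that $\int_A(\omega+\eps|\nab u|^2)\le C$.

Let $V$ be one of the fields $X_k,T_k$. Put $Z_i=[V,X_i]\in V_2$ and $q_V=\omega|Vz|^2+\eps|V\nab u|^2$. Differentiating \eqref{EL} gives
$$\sum_i(X_iVa_i+Z_ia_i)+\eps\sum_kT_k^2Vu=\lambda V(u-f).$$
Multiply by $\chi^2Vu$, where $\chi$ is $\zeta$ or $\zeta^2$, and integrate by parts. We have $X_iVu=VX_iu-Z_iu$, and $\lambda\,Vu\,V(u-f)\ge-C$ by \eqref{fid}. Using \eqref{ell}, and Young's inequality for the terms containing $\nab\chi$, we obtain
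\begin{equation}\label{cacc}
\frac12\int\chi^2q_V\le C+C\int|\nab\chi|^2|Vu|^2\Bigl(\frac1\omega+\eps\Bigr)+\sum_i\int\chi^2\bigl(Va_i\,Z_iu+Vu\,Z_ia_i\bigr).
\end{equation}

{\bf (Step 1)} If $V=T_k$, then $Z_i=0$. The choice $\chi=\zeta^2$ gives $\int\zeta^4q_V\le C\mathcal A$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{half}
\int\zeta^2\bigl(\omega|\mathbf Tz|+\eps|\nabla u||\mathbf T\nabla u|\bigr)+\int\zeta|\mathbf Tu|\le C\mathcal A^{1/2}.
\end{equation}

{\bf (Step 2)} Let $V=X_k$ and $\chi=\zeta$. The integral containing $\nab\chi$ in \eqref{cacc} is bounded, and $\int\zeta^2Vu\,Z_ia_i$ is controlled by \eqref{half}. The term $\eps\sum_i\int\zeta^2VX_iu\,Z_iu$ is at most $\frac14\int\zeta^2q_V+C$. In the remaining term we exchange the commuting derivatives $V$ and $Z_i$ by two integrations by parts:
$$\int\zeta^2\,Vz_i\,Z_iu=\int\zeta^2\,Z_iz_i\,Vu+2\int\zeta z_i\,(Z_i\zeta\,Vu-V\zeta\,Z_iu).$$
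By \eqref{half} this is $O(\mathcal A^{1/2})$. Therefore
\begin{equation}\label{hor}
\int\zeta^2\omega|\nabla z|^2\le C\mathcal A^{1/2}.
\end{equation}

{\bf (Step 3)} Let $T=[X_i,X_j]$ and $Y=z_jX_i-z_iX_j$. Then $Yu=0$ and $Tu=X_i(\omega z_j)-X_j(\omega z_i)$. Differentiating the first identity along $T$, we find
\begin{equation}\label{transport}
Tu=\dv(\omega Y),\qquad|YTu|\le2\omega|Tz|,\qquad|\dv Y|\le2|\nabla z|.
\end{equation}
Let $G(t)=\log\frac t{1+\eps t}$. For $t\ge\eps$ we have $|G(t)|\le C\ell$ and $\frac1t-\eps\le G'(t)\le\frac1t$, with $G'>0$. Since $Y\omega=Tu-\omega\dv Y$, \eqref{transport} gives
$$G'(\omega)(Tu)^2\le\dv\bigl(G(\omega)\,Tu\,Y\bigr)+C\ell\bigl(\omega|Tz|+|Tu||\nabla z|\bigr).$$
Multiply by $\zeta^2$, integrate, and sum over $T=T_1,\dots,T_l$. By \eqref{half} and \eqref{hor},
$$\mathcal A\le C+C\ell\bigl(\mathcal A^{1/2}+\mathcal A^{1/2}\mathcal A^{1/4}\bigr)\le C\ell\mathcal A^{3/4}.$$
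As $\mathcal A$ is finite, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Take $\varphi\in C_c^\infty(A;[0,1])$ equal to 1 near $\supp\psi$. For $g=\exp V\in O_r$, let $\tilde V$ be the right invariant field equal to $V$ at $e$, and put $\Phi_g(p)=\exp(\varphi(p)V)p$. For small $r$ this is a diffeomorphism of $A$, equal to the identity outside $\supp\varphi$. Its Jacobian is $1+\tilde V\varphi$, and
$$\nabla(u\circ\Phi_g)=(\nabla u)\circ\Phi_g+\bigl((\tilde Vu)\circ\Phi_g\bigr)\nabla\varphi.$$
Set $\beta_g=(\tilde Vu)\nabla\varphi-(\tilde V\varphi)\nabla u$. A change of variables gives
$$\int_A|\nabla(u\circ\Phi_g)|\le\int_A|\nabla u+\beta_g|+Cr^2\int_{\supp\varphi}|\nab u|.$$
We have $|\beta_g|\le Cr|\nab u|$, $\beta_{g^{-1}}=-\beta_g$, and
$$|\nabla u+\beta_g|\le\omega+\langle z,\beta_g\rangle+\frac{|\beta_g|^2}{2\omega}.$$
The linear term vanishes when we average in $g$. So Proposition~\ref{vert} yields
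\begin{equation}\label{second}
\frac1{|O_r|}\int_{O_r}\int_A|\nabla(u\circ\Phi_g)|\,dg\le\int_A\omega+Cr^2\ell^4.
\end{equation}
Let $v$ be the mean of the functions $u\circ\Phi_g$. It is admissible in Lemma~\ref{approx}. The mean of $|\nabla(u\circ\Phi_g)|$ is at least $|\nabla v|$ everywhere, and on $\supp\psi$ the difference equals $|\nabla u|_r-|\nabla u_r|$. Hence
$$\int\psi\bigl(|\nabla u|_r-|\nabla u_r|\bigr)\le\int_A\omega+Cr^2\ell^4-\int_A|\nabla v|\le Cr^2\ell^4.$$

It remains to replace $u$ by $\uno_E$. By \eqref{comp} with the cutoff $\psi_r$,
$$\int\psi\mu_r\le\int\psi|\nabla u|_r+Cr^3.$$
Since the Riemannian perimeter of $O_r$ is at most $C|O_r|/r$, we also have
$$\int\psi\,|\nabla u_r-\nabla(\uno_E)_r|\le Cr^{-1}\|u-\uno_E\|_{L^1(A)}\le Cr^2.$$
The last three inequalities prove the theorem.
\end{proof}

\section{Sets with constant normal have few jumps}\label{sconst}

In this section and in Subsection~\ref{sstop} we work in a free Carnot group $\F$ of rank $m$ and step $s\ge3$. We denote by $n$ and $Q$ its topological and homogeneous dimensions, and we write $X=X_1$.

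\subsection{Stretching the tangential directions}
Let $\W=\{p:\hat p_1=0\}$. Every point of $\F$ is uniquely $w\exp(hX)$ with $w\in\W$, and the Haar measure is $dw\,dh$. The same holds with the factors in the opposite order. The Lie algebra of $\W$ is generated by the fields $\ad_X^jX_i$, with $j\ge0$ and $i\ge2$.

Since $\F$ is free, for $t>0$ there is an automorphism $S_t$ with $S_tX=X$ and $S_tX_i=tX_i$ for $i\ge2$. It is $\max\{1,t\}$-Lipschitz, and its Jacobian is $t^q$ for an integer $q\ge5$. On $\W$ the maps $S_t$ are dilations with weights at least 1. So $\W$ has a left invariant distance which is homogeneous with respect to them \cite{HS}. Its balls are denoted by $U_t(w)$, and Hausdorff measures in $\W$ refer to this distance. We define boxes and rescaled sets by
$$\Pi(w,t,R)=U_t(w)\exp\bigl((-R,R)X\bigr),\qquad F_{w,t}=S_{1/t}(w^{-1}F).$$
If $S_tZ=tZ$, then $Z\uno_{F_{w,t}}$ is $t^{1-q}$ times the push-forward of $Z\uno_F$. For $X$ the factor is $t^{-q}$. If $0\le u\le1$ and $Xu$ is a finite measure on the box, integration along the lines of $X$ gives
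\begin{equation}\label{flux}
(Xu)\bigl(\Pi(w,t,R)\bigr)\le C_0t^q.
\end{equation}

The failure of a set $F$ to have normal $X$ is recorded by the measure
$$\df_F=(X\uno_F)^-+\sum_{i\ge2}|X_i\uno_F|.$$
The next lemma is a quantitative form of the cone property of \cite{BL2}.

\begin{lemma}\label{spread}
There are $M\ge2$ and $\kappa\in(0,1)$ such that
$$|F\cap B_\sigma(p)|>M\sigma\df_F(B_{M\sigma}(p))\quad\Longrightarrow\quad|F\cap B_{M\sigma}(p)|\ge\kappa\sigma^Q.$$
The same holds with $\F\setminus F$ in place of $F$ in the two intersections.
\end{lemma}
\begin{proof}
We may take $p=e$ and $\sigma=1$. Let $M=2n$. By Krener's theorem \cite{Kre} there are indices $i_1,\dots,i_n$ such that
$$\Gamma=\{\exp(t_1X_{i_1})\cdots\exp(t_nX_{i_n}):0<t_j<1\}$$
has nonempty interior. Let $A=F\cap B_1(e)$ and $g\in\Gamma$, and multiply $A$ on the right by the factors of $g$, one at a time. By slicing along the corresponding lines, at each step a set of measure at most $\df_F(B_M(e))$ leaves $F$. Hence $|Ag\cap F|\ge|A|/2$. Integrating in $g$,
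$$\tfrac12|A||\Gamma|\le\int_A|y\Gamma\cap F|\,dy\le|A|\,|F\cap B_M(e)|.$$
For the complement use $\Gamma^{-1}$.
\end{proof}

Let $\mathcal C$ be the class of sets with $\df_F=0$ in $\F$, including $\emptyset$ and $\F$. It is invariant under $F\mapsto F_{w,t}$, and by \eqref{flux} it is compact for local convergence in measure. For $F\in\mathcal C$ we define the closed set of \emph{jumps}
$$J(F)=\bigl\{w\in\W:\ w\exp(-X)\in\supp\uno_F,\ \ w\exp(X)\in\supp\uno_{\F\setminus F}\bigr\},$$
where the supports are essential supports. By Lemma~\ref{spread}, in the class $\mathcal C$,
\begin{equation}\label{usc}
F_j\to F,\quad J(F_j)\ni w_j\to w\qquad\Longrightarrow\qquad w\in J(F).
\end{equation}

\subsection{New invariant directions}

\begin{lemma}\label{new}
Let $F\in\mathcal C$, and let $Z$ be a left invariant field with $S_tZ=tZ$ and $Z\uno_F=0$. Put $Z'=[Z,X]$. For all $w\in\W$ outside a set of dimension at most $q-3$, every limit point $F'$ of $F_{w,t}$ as $t\downarrow0$ satisfies $Z'\uno_{F'}=0$.
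\end{lemma}
\begin{proof}
We first show that, if $P\ge0$ is a polynomial on $\R$ of degree at most $s$ and $k\ge1$, then
\begin{equation}\label{poly}
\int_0^1(|P'|-kP)^+\le Ck^{-2}\int_0^1P.
\end{equation}
Normalize $\int_0^1P=1$, so that $|P''|\le C$ on $[-1,2]$. Taylor's formula for $P(\tau\pm1/k)\ge0$ gives $|P'|-kP\le C/k$ on $[0,1]$. Also $P'/P=\sum_j(\tau-\tau_j)^{-1}$, where the $\tau_j$ are the complex roots. So $|P'|>kP$ only within distance $s/k$ of a root, and \eqref{poly} follows.

Let $u$ be a smooth average of left translates of $\uno_F$. Then $0\le u\le1$, $Xu\ge0$ and $Zu=0$, so that $Z^jXu=(\ad_Z^jX)u$. Hence $\tau\mapsto Xu(p\exp(\tau Z))$ is a nonnegative polynomial of degree less than $s$, with derivative $Z'u(p\exp(\tau Z))$. Integrate \eqref{poly} in $p$ and use \eqref{flux}. For compact $K\subset\F$ we get
$$\int_K\bigl(|Z'u|-kXu\bigr)^+\le C_Kk^{-2},$$
with $C_K$ independent of $u$. In particular $Z'\uno_F$ is a Radon measure.

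Fix $R,\theta>0$. Suppose that $K$ contains $N$ disjoint boxes $\Pi_i=\Pi(w_i,t,R)$ with $|Z'\uno_F|(\Pi_i)>\theta t^{q-1}$. By lower semicontinuity the same inequalities hold for $u$ close to $\uno_F$. For small $t$ take $k=\theta/(2C_0t)$. Then \eqref{flux} gives $N\theta t^{q-1}/2\le C_Kk^{-2}$, that is, $N\le Ct^{3-q}$.

By \eqref{limsup}, applied for countably many $K,R,\theta$, outside a set of dimension at most $q-3$ we have $t^{1-q}|Z'\uno_F|(\Pi(w,t,R))\to0$ for all $R$. Since $S_tZ'=tZ'$, this means that $Z'\uno_{F_{w,t}}\to0$ locally.
\end{proof}

\begin{proposition}\label{jumps}
For every $\alpha>q-3$ there is $C_\alpha$ such that, for all $F\in\mathcal C$ and $t\in(0,1)$, the set $J(F)\cap\overline U_1(e)$ is covered by $C_\alpha t^{-\alpha}$ open balls of radius $t$.
\end{proposition}
\begin{proof}
{\bf (Step 1)} We show that $\mathscr H^\alpha(J(F))=0$ for all $F\in\mathcal C$, by dimension reduction as in \cite{Fed70}. Suppose that $\mathscr H^\alpha(J(F))>0$, and that $F$ is invariant along $\ad_X^jX_i$ for all $i\ge2$ and $j\le j_0$. The invariance always holds with $j_0=0$. By \cite[2.10.19(2)]{Fed69}, at $\mathscr H^\alpha$-a.e. $w\in J(F)$ the Hausdorff content satisfies
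$$\limsup_{t\downarrow0}t^{-\alpha}\mathscr H^\alpha_\infty\bigl(J(F)\cap U_t(w)\bigr)>0.$$
Choose such a $w$ outside the exceptional sets of Lemma~\ref{new} for the fields $Z=\ad_X^{j_0}X_i$. Let $F'\in\mathcal C$ be a limit of $F_{w,t}$ along a sequence realizing the upper limit. By \eqref{usc}, every open cover of $J(F')\cap\overline U_1(e)$ eventually covers $J(F_{w,t})\cap\overline U_1(e)$ along this sequence. So $\mathscr H^\alpha(J(F'))>0$. Moreover $F'$ has the invariance property with $j_0+1$ in place of $j_0$.

After $s$ steps we obtain a set in $\mathcal C$ with nonempty jump set which is invariant along generators of the Lie algebra of $\W$, hence under $\W$. Such a set is $\{\hat p_1>c\}$ for some $c\in[-\infty,\infty]$, and has no jumps. This is a contradiction.

{\bf (Step 2)} By Step 1, $J(F)\cap\overline U_1(e)$ has a finite cover by balls $U_{t_i}(w_i)$ with $t_i\le1/2$ and $\sum t_i^\alpha\le1$. By \eqref{usc} the same cover works for all sets of $\mathcal C$ near $F$. As $\mathcal C$ is compact, we can require $t_i\ge t_0$, with $t_0>0$ independent of $F$.

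Apply this to $F_{w_i,t_i}$ to subdivide each ball of radius larger than $t$, and repeat. The sum of the $\alpha$-th powers of the radii never increases, and the process ends with all radii in $[t_0t,t]$. So there are at most $(t_0t)^{-\alpha}$ balls.
\end{proof}

\section{Small excess implies flatness at most points}\label{salmost}

\subsection{Approximate jumps}\label{sstop}
For a Borel set $F\subset\F$ and $\sigma,\delta>0$ put
$$J(F;\sigma,\delta)=\bigl\{p\in\F:\ |B_\sigma(p\exp(-X))\cap F|\ge\delta,\ \ |B_\sigma(p\exp X)\setminus F|\ge\delta\bigr\}.$$
Let $e_1=(1,0,\dots,0)\in\R^m$.

\begin{proposition}\label{stop}
For $\eta\in(0,1/2)$ there are $C,R,\sigma_0>0$ with the following property. Let $L\ge C$, $\sigma\le\sigma_0L^{-\eta}$ and $\delta\le\kappa\sigma^Q$. Let $A\subset\F$ be bounded and open, and let $F$ have finite perimeter in $A'=A\cdot\Pi(e,RL,R)$. Then
$$|J(F;\sigma,\delta)\cap A|\le C\delta^{-4}\int_{A'}\bigl(L^{\eta-3}+|\nu_F-e_1|^2\bigr)\,d|D\uno_F|.$$
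\end{proposition}
\begin{proof}
Let $\alpha=q-3+\eta$. Use Proposition~\ref{jumps} with the exponent $\alpha-\eta/2$ to fix $b\ge M^{1/\eta}$ such that, for all $F\in\mathcal C$, the set $J(F)\cap\overline U_1(e)$ is covered by at most $b^\alpha$ open balls of radius $1/(2b)$.

{\bf (Step 1)} There are $R$ and $\sigma_0$ such that, if $\sigma,\delta\le\sigma_0$ and $\df_F(\Pi(e,R,R))\le\delta^2$, then $J(F;\sigma,\delta)\cap U_1(e)$ is covered by at most $b^\alpha$ balls of radius $1/(2b)$.

Otherwise there are counterexamples $F_j$ with $R_j\to\infty$ and $\sigma_j,\delta_j\to0$. By \eqref{flux} their perimeters are locally bounded, so we may assume $F_j\to F\in\mathcal C$. Suppose that $w_j\in J(F_j;\sigma_j,\delta_j)\cap U_1(e)$ and $w_j\to w$. For each fixed $\tau>0$ and large $j$, Lemma~\ref{spread} applies with radius $\tau$ at the points $w_j\exp(\mp X)$, because $\delta_j>M\tau\delta_j^2$. Passing to the limit we get $w\in J(F)$. So the cover of $J(F)\cap\overline U_1(e)$ works for $F_j$ when $j$ is large, a contradiction.

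We may enlarge $R$ and decrease $\sigma_0$. In particular we assume that $B_3(e)\subset\Pi(e,R,R)$ and $\sigma_0<b^{-q}$.

{\bf (Step 2)} Let $N\ge1$ satisfy $b^N\le L<b^{N+1}$, so that $M^N\sigma\le\sigma_0$. For $w\in\W\cap A\cap J(F;\sigma,\delta)$, let $k(w)$ be the first $k\in\{1,\dots,N\}$ with
$$\df_{F_{w,b^k}}\bigl(\Pi(e,R,R)\bigr)>\delta^2.$$
Put $k(w)=N+1$ if there is none. We claim that
\begin{equation}\label{persist}
e\in J(F_{w,b^i};M^i\sigma,\delta)\qquad\text{for }0\le i<k(w).
\end{equation}
This holds for $i=0$. Assume it for $i-1$, and let $\sigma'=M^{i-1}\sigma$. The map $S_{1/b}$ is 1-Lipschitz and fixes $\exp(\pm X)$. Hence
$$|F_{w,b^i}\cap B_{\sigma'}(\exp(-X))|\ge b^{-q}\delta>M\sigma'\delta^2.$$
By Lemma~\ref{spread}, $F_{w,b^i}$ has measure at least $\kappa\sigma^Q\ge\delta$ in $B_{M\sigma'}(\exp(-X))$. The complement is treated in the same way, which proves \eqref{persist}.

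Let $J_k=\{w:k(w)=k\}$ and take $w\in J_k$. For $1\le i<k$, by \eqref{persist} at the points of $J_k$ and Step 1 applied to $F_{w,b^i}$, the set $J_k\cap U_{b^i}(w)$ is covered by at most $b^\alpha$ balls of radius $b^{i-1}$ centred in $J_k$. Iterating, we find that the Haar measure in $\W$ of $J_k\cap U_{b^{k-1}}(w)$ is at most $Cb^{k\alpha}$.

{\bf (Step 3)} Let $w\in J_k$ with $k\le N$. Put $t=b^k$, $\Pi=\Pi(w,Rt,R)$ and $\mathcal E=\int_\Pi|\nu_F-e_1|^2\,d|D\uno_F|$. By \eqref{flux},
$$|D\uno_F|(\Pi)=X\uno_F(\Pi)+\mathcal E/2\le Ct^q+\mathcal E.$$
The choice of $k(w)$ and the Cauchy--Schwarz inequality give
$$\delta^2t^q<t\df_F(\Pi)\le Ct\,\mathcal E^{1/2}(t^q+\mathcal E)^{1/2}.$$
Hence $\mathcal E\ge c\delta^4t^{q-2}$.

If instead $w\in J_{N+1}$, then \eqref{persist} and the relative isoperimetric inequality show that $F_{w,b^N}$ has perimeter at least $c\delta$ in $B_3(e)$. Its defect there is at most $\delta^2$. If $\sigma_0$ is small, the derivative along $X$ therefore has mass at least $c\delta/2$. Scaling back, $|D\uno_F|(\Pi(w,Rb^N,R))\ge c\delta b^{Nq}/2$.

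For each $k$ choose a maximal $b^{k-1}$-separated subset of $J_k$. The corresponding boxes have bounded overlap and lie in $A''=A'\cap\{|\hat p_1|<R\}$. By Step 2, the measure in $\W$ of $\bigcup_kJ_k$ is at most
$$C\delta^{-4}\sum_{k=1}^Nb^{k(\eta-1)}\int_{A''}|\nu_F-e_1|^2\,d|D\uno_F|+C\delta^{-1}L^{\eta-3}|D\uno_F|(A'').$$
The sum is bounded independently of $N$. Apply this estimate to $\exp(-hX)F$ and $\exp(-hX)A$, and integrate over $h\in\R$.
\end{proof}

\subsection{Counting the balls which are not flat}
We return to a $\Lambda$-minimizer $E$ in an arbitrary Carnot group $\G$. For a unit vector $\xi$ and $\theta\in(0,1)$ let
$$N(\xi,\theta,r)=\bigl\{x\in\partial E:\ |\langle\xi,\hat y-\hat x\rangle|\ge\theta r\text{ for some }y\in\partial E\cap B_r(x)\bigr\}.$$

\begin{proposition}\label{count}
Let $K\subset\Omega$ be compact, $\theta\in(0,1)$ and $\eta>0$. There are $C,\rho_0>0$ such that, for $x_0\in K\cap\partial E$, $0<r\le\rho\le\rho_0$ and $|\xi|=1$, the set $N(\xi,\theta,r)\cap B_\rho(x_0)$ is covered by
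$$C\Bigl(\frac\rho r\Bigr)^{Q-1+\eta}\Bigl[\Bigl(\frac r\rho\Bigr)^3+\rho^{1-Q}\int_{B_{4\rho}(x_0)}|\nu-\xi|^2\,d\mu\Bigr]$$
balls of radius $r$.
\end{proposition}
\begin{proof}
After a translation, a dilation and a rotation of the basis of $V_1$, we have $x_0=e$, $r=1$ and $\xi=e_1$. We may assume that $\eta$ is small and $\rho$ is large. Let $\mathcal B$ be the quantity in square brackets. We write $\lesssim$ for inequalities up to a factor $C\rho^{C'\eta}$, with $C'$ depending only on $\G$. Such factors are harmless, since $\eta$ can be renamed at the end.

Let $\F$ be the free group of rank $m$ and step $\tilde s=\max\{s,3\}$, with homogeneous dimension $\tilde Q$. The canonical homomorphism $\pi:\F\to\G$ maps balls onto balls of the same radius. A nonnegative measure $\lambda$ on $\G$ lifts, by integration against the Haar measure of $\ker\pi$, to a measure $\tilde\lambda$ with
\begin{equation}\label{lift}
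c\tau^{\tilde Q-Q}\lambda\bigl(B_{\tau/2}(\pi p)\bigr)\le\tilde\lambda\bigl(B_\tau(p)\bigr)\le C\tau^{\tilde Q-Q}\lambda\bigl(B_\tau(\pi p)\bigr).
\end{equation}
The Haar measure lifts to the Haar measure, and $D\uno_E$ lifts to $D\uno_{\tilde E}$, where $\tilde E=\pi^{-1}E$. In particular $\tilde E$ satisfies \eqref{dens}, with $\tilde Q$ in place of $Q$.

Put $\sigma=\rho^{-2\eta}$ and $t=\sigma^{-\tilde s}$. Let $N'$ be the $\sigma$-neighbourhood of $N(e_1,\theta,1)\cap B_\rho(e)$, and let $\tilde N=\pi^{-1}N'\cap B_{3\rho}(e)$. The number of unit balls we need is at most $C\sigma^{-Q}|N'|$. By \eqref{lift}, it suffices to show that
\begin{equation}\label{goal}
|\tilde N|\lesssim\rho^{\tilde Q-1}\mathcal B.
\end{equation}

Let $p\in\tilde N$. There are $x,y\in\partial\tilde E$ with $d(p,x)<\sigma$, $d(x,y)<1$ and $|\hat y_1-\hat x_1|\ge\theta$. So we can write $p^{-1}y=\exp(\pm2h'X)w$, where $w$ lies in a fixed compact subset of $\W$ and $|h'-h|\le\sigma$ for some $h\in\sigma\mathbb Z\cap[\theta/4,1]$. Let $\Psi_h=S_{1/t}\circ\delta_{1/h}$ and $F_h=\Psi_h(\tilde E)$. The automorphism $\Psi_h$ is $C$-Lipschitz. The exponential coordinates of $\Psi_hw$ are $O(1/t)$, so $d(e,\Psi_hw)\le C\sigma$. It follows that
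$$\Psi_h(B_\sigma(x))\subset B_{C_1\sigma}(\Psi_hp),\qquad\Psi_h(B_\sigma(y))\subset B_{C_1\sigma}\bigl(\Psi_h(p)\exp(\pm2X)\bigr).$$
By the density estimates at $x$ and $y$, both $F_h$ and its complement have measure at least $\delta:=c\sigma^{\tilde Q}t^{-q}$ in each of these two balls. Therefore
\begin{equation}\label{isjump}
\Psi_h\bigl(p\exp(\pm hX)\bigr)\in J(F_h;C_1\sigma,\delta).
\end{equation}

Apply Proposition~\ref{stop} to $F_h$, with $A=\Psi_h(B_{3\rho+1}(e))$ and $L=c\rho/t$. Its hypotheses hold for large $\rho$. Since $\Pi(e,RtL,R)=S_{tL}\Pi(e,R,R)\subset B_{CtL}(e)$, we have $A'\subset\Psi_h(B_{4\rho}(e))$ if $c$ is small. For real $v_1,v_2$ and $t\ge1$, concavity in $v_2^2$ gives
$$\sqrt{v_1^2+t^2v_2^2}-v_1\le t^2\Bigl(\sqrt{v_1^2+v_2^2}-v_1\Bigr).$$
So the measures $|D\uno_F|$ and $|\nu_F-e_1|^2|D\uno_F|=2(|D\uno_F|-X\uno_F)$, for $F=F_h$, are at most $Ct^2$ times the push-forwards of the same measures for $\tilde E$. By \eqref{lift} and \eqref{dens} we obtain
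$$|J(F_h;C_1\sigma,\delta)\cap A|\lesssim\rho^{\tilde Q-1}\mathcal B.$$
There are at most $1/\sigma$ values of $h$, and $\Psi_h^{-1}$ has Jacobian at most $t^q$. Thus \eqref{isjump} implies \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (ii) was proved in Section~\ref{stwo}.

(i) Fix a compact $K\subset\Omega$ and $\theta\in(0,1)$. For $r=2^{-k}$ let $\rho=r^{s/(s+1)}$. Choose a maximal $\rho$-separated set $\{x_j\}\subset K\cap\partial E$, and unit vectors $\xi_j$ minimizing $\int_{B_{4\rho}(x_j)}|\nu-\xi_j|^2d\mu$. There are at most $C\rho^{1-Q}$ points $x_j$. By \eqref{dens}, Lemma~\ref{loss} and Proposition~\ref{rough},
$$\sum_j\int_{B_{4\rho}(x_j)}|\nu-\xi_j|^2d\mu\le C\sum_j\int_{B_\rho(x_j)}\Exc(x,5\rho)\,d\mu(x)\le C\rho^{1/s}.$$
By Proposition~\ref{count}, for every $\eta>0$ the set $N_k(\theta)=\bigcup_jN(\xi_j,\theta,r)\cap B_\rho(x_j)$ is covered by
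$$Cr^{1-Q-\eta}\bigl((r/\rho)^3+\rho^{1/s}\bigr)\le Cr^{1-Q+\frac1{s+1}-\eta}$$
balls of radius $r$. By \eqref{limsup} and Proposition~\ref{rough}, the set
$$N=(\partial E\setminus\mathscr FE)\cup\bigcup_{i\ge2}\limsup_kN_k(1/i)$$
has dimension at most $Q-1-\frac1{s+1}$.

Let $x\in K\cap\partial E\setminus N$. Since $x\in\mathscr FE$, the vectors $\xi_j$ of the balls containing $x$ tend to $\nu(x)$ as $k\to\infty$. Hence $\langle\nu(x),\hat y-\hat x\rangle=o(d(x,y))$ for $y\in\partial E$, $y\to x$. The characteristic function of any tangent $F$ at $x$ is therefore constant on each side of $\partial H_{\nu(x)}$. As $e\in\partial F$ and $\nu_F\equiv\nu(x)$, we have $F=H_{\nu(x)}$. So $x$ is regular.

(iii) Now $\partial E=\mathscr FE$. Repeat the argument with $\rho=\rho_0$ fixed and $\xi_j=\nu$. The set $N_k(\theta)$ is then covered by $Cr^{4-Q-\eta}$ balls of radius $r$.
\end{proof}

\section{Minimal boundaries in $\Hei^1$ are ruled}\label{sruled}

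We keep the notation of Section~\ref{stwo}, with $T=[X_1,X_2]$ and $Y=z_2X_1-z_1X_2$. Let $A_0\Subset A$ be an arbitrary open set. In $\Hei^1$, contact flows allow us to remove the logarithm from the estimates on $z$.

\begin{lemma}\label{contact}
For $V\in\{X_1,X_2,T\}$ we have, uniformly in $r$,
$$\int_{A_0}\langle Vz,V\nabla u\rangle+\eps|V\nab u|^2\le C,\qquad\int_{A_0}|Tu|\le C.$$
\end{lemma}
\begin{proof}
At each point the first integrand is a nonnegative quadratic form in $V$. So it suffices to bound its integral for right invariant fields $V$. Such a field is a contact field. Multiplying its contact Hamiltonian by a cutoff, we get a contact field $V'$ with compact support in $A$ which equals $V$ on $A_0$. Let $\Phi_t$ be its flow.

Since $\Phi_t$ preserves the horizontal bundle, a change of variables gives
$$\mathcal J(u\circ\Phi_t)=\int_A\Bigl(\sqrt{\eps^2+|M_t\nabla u|^2}+\frac\eps2|N_t\nab u|^2+\frac\lambda2(u-f\circ\Phi_{-t})^2\Bigr)j_t.$$
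Here the matrices $M_t,N_t$ and the Jacobian $j_t$ are smooth and independent of $r$, and $M_0,N_0$ are the identity. By \eqref{fid} and Lemma~\ref{approx}, the second derivative at $t=0$ is at most $C$. As $u$ is a critical point, this derivative equals the second variation of the convex functional $\mathcal J$ in the direction $V'u$. On $A_0$ we have $\nab V'u=V\nab u$, and the first estimate follows.

By \eqref{ell} we deduce that $\int_{A_0}\omega|\nab z|\le C$. Let $G(\omega,\tau)=\omega\tau/\sqrt{\omega^2+\tau^2}$. Then $|G|\le\omega$, both partial derivatives of $G$ are bounded by 1, and
$$\tau\,\partial_\omega G=\tau^4(\omega^2+\tau^2)^{-3/2}\ge|\tau|/3-\omega.$$
So \eqref{transport} gives
$$\dv\bigl(G(\omega,Tu)Y\bigr)\ge|Tu|/3-\omega-C\omega|\nab z|.$$
Integrate against a cutoff. Since $A_0$ is arbitrary, the second estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ruled}]
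Since $u\to\uno_E$ as $r\downarrow0$, Lemma~\ref{contact} shows that $T\uno_E$ is a Radon measure. So $E$ has locally finite Euclidean perimeter.

Next we show that $\int_{A_0}\omega|Yz|\to0$. With $\dv z=X_1z_1+X_2z_2$, we have
$$Yz_1=z_2\dv z-\tfrac12X_2|z|^2,\qquad Yz_2=-z_1\dv z+\tfrac12X_1|z|^2.$$
By \eqref{EL} and Lemmas~\ref{approx} and~\ref{contact},
$$\int_{A_0}\omega|\dv z|\le C\lambda+C\Bigl(\eps\int_A\omega^2\Bigr)^{1/2}\longrightarrow0.$$
Since $|z|^2=1-\eps^2/\omega^2$, the second inequality in \eqref{ell} gives
$$\int_{A_0}\omega\bigl|\nabla|z|^2\bigr|\le2\int_{A_0}\frac{\eps^2}{\omega^2}|\nabla\nabla u|\le C\Bigl(\int_A\frac{\eps^2}\omega\Bigr)^{1/2}\le C\eps^{1/2}.$$
This proves the claim.

Consider the vector field $\mathcal Y=\xi_2X_1-\xi_1X_2$ on $A_0\times\R^2$, where $\xi$ is the second variable. Let $\chi\in C_c^1(A_0\times\R^2)$. Testing $Tu=\dv(\omega Y)$ with $\chi(p,z(p))$ gives
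$$\Bigl|\int(\mathcal Y\chi)(p,z(p))\,\omega(p)\,dp\Bigr|\le C\sup|\chi|+o(1).$$
By Lemma~\ref{approx}, the measures $(\nabla u,\eps)\,dp$ converge weakly$^*$ in $A$ to $(\nu\mu,0)$, and their total masses converge. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} then yields
$$\Bigl|\int\mathcal Y\chi\,d\tilde\mu\Bigr|\le C\sup|\chi|,$$
where $\tilde\mu$ is the image of $\mu$ under $p\mapsto(p,\nu(p))$.

The field $\mathcal Y$ does not vanish on $\supp\tilde\mu$. Disintegrate $\tilde\mu$ and its derivative along the orbits of $\mathcal Y$ in a flow box. The last estimate says that almost every conditional measure has a density of bounded variation. This density is positive and continuous at almost every point of the measure it defines. Hence $\tilde\mu$-a.e. point lies in an open arc of an orbit contained in $\supp\tilde\mu$. The orbit through $(x,\nu(x))$ projects to the horizontal line through $x$ orthogonal to $\nu(x)$, and $\supp\tilde\mu$ projects into $\partial E$.
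\end{proof}

\section{Examples}\label{sex}

We use the usual calibration argument. Suppose that smooth horizontal fields $z^j$ are divergence-free, satisfy $|z^j|\le1$, and converge $|D\uno_E|$-a.e. to $\nu_E$. If $E\Delta F\Subset A$, then
$$|D\uno_F|(A)\ge\int_Az^j\cdot dD\uno_F=\int_Az^j\cdot dD\uno_E\longrightarrow|D\uno_E|(A).$$
So $E$ is a minimizer.

\subsection{The bounds $Q-3$ and $Q-4$ are attained}
Both examples are well known; see \cite{Rit,BL1} for many others. Realize $\Hei^1$ on $\R^3$ with $X_1=\partial_1$ and $X_2=\partial_2+x_1\partial_3$. The set $\{x_3>0\}$ is calibrated by mollifications of $(\operatorname{sign}x_1)X_2$. It is invariant under dilations and under left translations along the $x_2$-axis, and it is not a vertical halfspace. So this axis, of dimension $1=Q-3$, is singular. The same argument applies to the preimage of this set in any nonabelian free Carnot group. Its singular set contains a homogeneous subgroup of dimension $Q-3$.

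Realize the Engel group, for which $Q=7$, with $X_1=\partial_1$ and $X_2=\partial_2-x_1\partial_3+\frac12x_1^2\partial_4$. The cone $\{x_4>0\}$ has constant normal $X_2$ and is not a vertical halfspace. It is invariant under left translations by the subgroup $\{x_1=x_4=0\}$. This subgroup is therefore singular, and its dimension is $3=Q-4$.

\subsection{A dense singular set}

\begin{proposition}
There is a minimizer in an open subset of $\Hei^1$ whose boundary is a Euclidean Lipschitz graph and whose singular set is dense in the boundary.
\end{proposition}
\begin{proof}
Let $K\subset\R^2$ be a bounded open convex set whose corners are dense in $\partial K$. Let $\phi$ be the Euclidean distance from $\partial K$, a concave function on $K$. The set $\Sigma$ of points with more than one nearest point on $\partial K$ is dense in $K$ (compare \cite{San}). Indeed, on a disc missing $\Sigma$ the nearest point would depend continuously on the point and would never be a corner. It would thus be constant, which contradicts concavity.

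We use the transport density of the limit torsion problem \cite{BDM}, namely the measure $\varrho$ defined by
$$\int\chi\,d\varrho=\int_K\int_0^{\phi(y)}\chi\bigl(y-t\nabla\phi(y)\bigr)\,dt\,dy.$$
Gradients are Euclidean in this proof. As $\nabla\phi$ is constant on the segments of integration, $-\dv(\varrho\nabla\phi)=1$ in $K$. By concavity, $y\mapsto y-t\nabla\phi(y)$ does not decrease distances. So $\varrho$ is a bounded function, and almost everywhere
$$\varrho(x)\le\sup\{|y-x|:\ y\in K,\ \phi(y)=\phi(x)+|y-x|\}.$$
At a point $x^0\in\Sigma$ the function $\phi$ has a supergradient $\xi$ with $|\xi|<1$, so $\phi(y)\le\phi(x^0)+|\xi||y-x^0|$. It follows that
\begin{equation}\label{vanish}
\varrho(x)\le\frac{2|x-x^0|}{1-|\xi|}\qquad\text{for a.e. }x\in K.
\end{equation}

The field $z=(\partial_2\phi,-\partial_1\phi)$ is divergence-free and has unit length, and $\operatorname{curl}(\varrho z)=1$. Hence there is a Lipschitz function $g$ on $K$ with $\nabla g=(0,x_1)-\varrho z$. In the coordinates above let $E=\{x_3>g(x_1,x_2)\}\subset K\times\R$. Then $D\uno_E$ is the lift to the graph of $\varrho z\,dx_1dx_2$. So $E$ is calibrated by mollifications of $z_1X_1+z_2X_2$.

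Let $x^0\in\Sigma$, and move $(x^0,g(x^0))$ to the origin by a left translation. The graph becomes that of $\tilde g(y)=g(x^0+y)-g(x^0)-x^0_1y_2$. By \eqref{vanish}, $|\nabla\tilde g(y)|\le C|y|$, so $|\tilde g(y)|\le C|y|^2$. Every tangent at this point contains $\{y_3>C(y_1^2+y_2^2)\}$ and misses $\{y_3<-C(y_1^2+y_2^2)\}$. It is therefore not a vertical halfspace, and all points of the graph above $\Sigma$ are singular.
\end{proof}

\end{document}
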